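\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Exact loss of regularity for radial cubic NLS]{Exact loss of regularity
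for the radial cubic Schr\"odinger equation below scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on $\R^3$, for radial data
of any size which are rougher than the scale invariant space $\dot H^{1/2}$.
Every radial datum in $L^2$ generates a global weak solution, which is a strong
limit of smooth solutions, conserves mass and scatters. For small $\theta>0$, the
quantity $\|\psi\|_{\dot H^\theta}^2+\|\psi\|_{L^{2+2\theta}}^{2+2\theta}$ stays
comparable to its initial value for all time. Hence, for small $s>0$, data in
$H^s$ give solutions bounded in $H^{2s/(3-2s)}$: the exponent found by Lebeau,
Carles and Alazard--Carles is exact in this range. The proof uses the Lax pair of
the one-dimensional equation outside a time dependent core, whose size is
controlled by Morawetz estimates at the level of the mass.
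\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the defocusing cubic Schr\"odinger equation
\begin{equation}\label{eq:nls}
i\partial_t\psi+\frac12\Delta\psi=|\psi|^2\psi,\quad \psi_{\mid t=0}=f_0,\quad x\in\R^3,
\end{equation}
for radial data $f_0\in H^s(\R^3)$ in the supercritical range
\[
0\le s<s_c=\frac12 .
\]
For $0<s<s_c$, solutions may lose derivatives instantaneously, and
\cite{CaARMA,ACMA,CaGa} bound this loss from below. We bound it from above, and
the two bounds agree when $s$ is small.

\subsection{Context}
Equation \eqref{eq:nls} is locally well-posed in $H^s$ for $s\ge\frac12$
\cite{CW90}. Solutions are global and scatter for $s>\frac12$, by Dodson
\cite{Dodson} in the radial case and by Su and Zhao \cite{SuZhao} in general. At
the critical regularity, Kenig and Merle \cite{KeMe} reduced the problem to an a
priori bound, which Chen, Shen, Su, Wu and Zhao \cite{CSSWZ} recently proved for
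radial data.

Below $s_c$, the deterministic results are negative. Norm inflation in $H^s$ is
due to Christ, Colliander and Tao \cite{CCT}. Following Lebeau's work on wave
equations \cite{Lebeau}, Carles \cite{CaARMA} constructed data tending to zero in
$H^s$ whose solutions become unbounded, in vanishing time, in $H^\sigma$ for every
\begin{equation}\label{eq:I}
\sigma>I(s):=\frac{s}{1+s_c-s}=\frac{2s}{3-2s}.
\end{equation}
This was extended to other powers in \cite{ACMA,Thomann}. Carles and Gassot
\cite{CaGa}, building on \cite{CampsGassot}, obtained the same loss near any
datum, and along the regularizations of fixed data in a dense ``pathological
set''.

These results leave two questions. Is $I(s)$ the true exponent, or only the one
produced by a particular family of concentrating profiles? And does a general
supercritical datum generate a solution at all? The mass does not control
$|\psi|^2\psi$ in $L^1_{\rm loc}$, and the energy may be infinite, so the usual
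compactness method does not apply. For energy-supercritical powers, the exponent
is optimal at the one value of $s$ for which it equals $1$, thanks to the energy
\cite{ACMA}. For \eqref{eq:nls}, we know of no earlier bound in any $H^\sigma$,
$\sigma>0$, in terms of a supercritical Sobolev norm of the datum, even with
radial symmetry. Solutions are known to exist for randomized data; see e.g.\
\cite{BOP}.

\subsection{Main results}
Our first result holds half a derivative below scaling.

\begin{theorem}[Global solutions for radial data of finite mass]\label{thm:L2}
Let $f_0\in L^2(\R^3)$ be radial. Let $f_{0,n}\in H^1(\R^3)$ be any radial
functions converging to $f_0$ in $L^2$, and let $\psi_n$ be the corresponding
solutions. Then a subsequence of $(\psi_n)$ converges in
\[
C([-T,T];L^2(\R^3))\cap L^3([-T,T]\times\R^3)\quad\text{for every }T>0 .
\]
Any such limit $\psi$ solves \eqref{eq:nls} in the sense of distributions and
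conserves mass, and there exist $\psi_\pm\in L^2$ such that
$\|\psi(t)-\mathrm e^{it\Delta/2}\psi_\pm\|_{L^2}\to0$ as $t\to\pm\infty$.
\end{theorem}

We call these functions \emph{limit solutions}. If $f_0\in H^1$, the usual
solution is one of them. Their regularity is governed by the quantities
\[
E_\theta(f)=\|f\|_{\dot H^\theta}^2+\|f\|_{L^{2+2\theta}}^{2+2\theta}\in[0,+\infty],
\]
which interpolate between the mass ($\theta=0$) and the energy ($\theta=1$).

\begin{theorem}[Fractional energies]\label{thm:E}
There is an absolute constant $\theta_0\in(0,\frac12)$ with the following
property. For $0<\theta<\theta_0$, there exists $C_\theta$ such that every limit
solution satisfies
\[
C_\theta^{-1}E_\theta(f_0)\le E_\theta(\psi(t))\le C_\theta E_\theta(f_0),\quad\forall t\in\R .
\]
\end{theorem}

The constant depends neither on the time nor on the size of the solution. The
exponent \eqref{eq:I} is exactly the one for which
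$\dot H^s(\R^3)\hookrightarrow L^{2+2I(s)}(\R^3)$, and this leads to our main
application.

\begin{theorem}[Exact loss of regularity]\label{thm:loss}
Define $s_0>0$ by $I(s_0)=\theta_0$, and let $\psi$ be any limit solution with
radial datum $f_0$.
\begin{enumerate}
\item If $0<s<s_0$ and $f_0\in H^s$, then
\[
\sup_{t\in\R}\|\psi(t)\|_{H^{I(s)}}\le C_s\left(\|f_0\|_{H^s}+\|f_0\|_{H^s}^{\frac3{3-2s}}\right).
\]
\item Let $0<\sigma<\theta_0$. If $f_0\in H^\sigma\cap L^{2+2\sigma}$, then
$\psi\in L^\infty(\R;H^\sigma)$. Otherwise, $\psi(t)\notin H^\sigma$ for almost
every $t$.
\item If $0<s<s_0$ and $f_0$ belongs to a certain dense $G_\delta$ subset of
$H^s_{\rm rad}$, then for almost every $t$, $\psi(t)$ belongs to $H^{I(s)}$ and to
no $H^\sigma$ with $\sigma>I(s)$.
\end{enumerate}
\end{theorem}

The second point identifies the pathological set. For
$I(s)<\sigma\le s$ with $\sigma<\theta_0$, a radial datum in $H^s$ loses the
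regularity $H^\sigma$ if and only if it is not in $L^{2+2\sigma}$.

\begin{remark}[Limits of the results]
The constant $\theta_0$ given by the proof is very small. For
$s_0\le s<\frac12$, we obtain a bound in $H^\sigma$ for all $\sigma<\theta_0$, so
the loss is never total, but we do not prove that $I(s)$ is optimal. We do not
claim that limit solutions are unique. The proof needs both the radial symmetry
and the cubic power.
\end{remark}

\subsection{Scheme of the proof}
In the hydrodynamical regime, a portion of the solution with amplitude $N$ expands
with velocity $N$. So we count large amplitudes together with large frequencies,
and set
\[
\cK^\theta_N(f)=\int_{\R^3}\min\Big(\frac{|\xi|}N,1\Big)^{2\theta}|\hat f(\xi)|^2\dd\xi
+\int_{\R^3}\min\Big(\frac{|f(x)|}N,1\Big)^{2\theta}|f(x)|^2\dd x .
\]
Most of the paper is devoted to the following estimate.

\begin{proposition}[Main a priori estimate]\label{prop:main}
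There exist $\theta_0\in(0,\frac12)$ and $C$ such that every radial $H^1$ solution
to \eqref{eq:nls} satisfies
\begin{equation}\label{eq:main}
\cK^1_N(\psi(t))\le C\,\cK^{\theta_0}_N(\psi(t')),\quad\forall t,t'\in\R,\ \forall N\in2^{\mathbb Z}.
\end{equation}
\end{proposition}

At supercritical regularity, high frequencies are not perturbative. Instead of a
Fourier cutoff, we use a nonlinear filter, given by the Riccati form of the
Zakharov--Shabat problem \cite{ZS} (Section~\ref{sec:filter}). On the line, this
spectral problem yields conserved quantities at every regularity above scaling
\cite{KoTa,KVZ}. Harrop-Griffiths, Killip and Vi\c san \cite{HKV} derived local
smoothing and compactness from the corresponding microscopic conservation laws,
and we borrow this idea. Equation \eqref{eq:nls} has no such exact laws, but in
the radial case the defect carries a factor $1/|x|$. One-dimensional entropies are
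used in a similar spirit for radial gas dynamics \cite{LeWe}.

In Section~\ref{sec:core}, we remove a ball centered at the origin, the
\emph{core}, outside of which the average density is small. Thin shells of large
amplitude may remain there, so the filter is still far from linear. In
Section~\ref{sec:morawetz}, we absorb the defect by combining two estimates for the
filtered densities. The first is of Morawetz type \cite{LiSt}. The second is
modelled on the one-dimensional interaction Morawetz estimate \cite{CGT,PlVe}.

Inside the core we use only the conservation of mass
(Section~\ref{sec:transfer}). Roughly speaking, we find that the mass which passes
\emph{above} frequency $N$ is bounded by the mass found \emph{near} frequency $N$
at the initial and final times. A hole-filling argument in the style of
\cite{Widman} turns this into \eqref{eq:main}. This last step is the reason why
$\theta_0$ is small. The theorems are proved in Section~\ref{sec:conclusion}.

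\smallskip
The parameters $\kappa,\nu,N,L,\eps,\eta$ are dyadic unless stated otherwise. The
constants in $\lesssim$ and $\approx$ are absolute. In particular they do not
depend on $\eps$, and we write $C_\eps$ for those which do.

\section{A nonlinear frequency filter}\label{sec:filter}

\subsection{Definition}
Until the end of Section~\ref{sec:transfer}, the datum is radial and belongs to the
Schwartz class. The solution is then global, and smooth in time with values in the
Schwartz class (see e.g.\ \cite{Caz}). We set
\[
q(t,r)=\psi(2t,x),\quad r=|x|,\qquad \mathrm dV=r^2\dd r,\qquad D=\partial_r+\frac2r,
\]
and a prime on a function of $r$ denotes $\partial_r$. The mass
$M_0=\int_0^\infty|q|^2\dd V$ is conserved, and
\begin{equation}\label{eq:q}
i\partial_tq+Dq'=2|q|^2q .
\end{equation}
Given $\kappa$, let $\lambda=\kappa-1/r$, and let $\Gamma=\Gamma_\kappa(t,r)$ solve
\begin{equation}\label{eq:ric}
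\Gamma'=\lambda\Gamma-q+\bar q\Gamma^2,\qquad \Gamma(t,+\infty)=0 .
\end{equation}
For large $r$, it is obtained by contraction from
\begin{equation}\label{eq:int}
r\Gamma(r)=\int_r^\infty\mathrm e^{\kappa(r-r_1)}\,r_1\,(q-\bar q\Gamma^2)(r_1)\dd r_1,
\end{equation}
and it decays rapidly, together with its derivatives in $(t,r)$. Since
\begin{equation}\label{eq:mod}
(|\Gamma|^2)'=2\RE\lambda\,|\Gamma|^2-2(1-|\Gamma|^2)\RE(\bar q\Gamma),
\end{equation}
it cannot reach the unit circle as $r$ decreases, as long as $\RE\lambda>0$. So
$\Gamma$ is defined for $r>1/\RE\kappa$, with $|\Gamma|<1$. This construction
makes sense for complex $\kappa$ with $\RE\kappa>0$, and is holomorphic in
$\kappa$.

For real $\kappa$ and $r\ge4/\kappa$, we define $a$, $y$, $\rho$, $\zeta$, the real
functions $g$ and $p$, and $e$ by
\begin{gather*}
a=|\Gamma|,\quad y=\frac1{1-a^2},\quad\rho=y-1=ya^2,\quad
\zeta=q-\lambda y\Gamma,\quad\bar\zeta\Gamma=g+ip,\\
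e=|\zeta|^2+\kappa^2\rho^2+\frac{\rho}{r^2}.
\end{gather*}
We add an index $\kappa$ when needed. One may think of $\kappa^2\rho$ and $e$ as
the densities of mass below and above frequency $\kappa$. From \eqref{eq:ric} and
$D\lambda=\kappa^2-\lambda^2$, we get
\begin{gather}
\Gamma'=-\zeta+\bar\zeta\Gamma^2,\qquad\rho'=-2yg,\qquad\bar q\Gamma=\lambda\rho+g+ip,\label{eq:alg}\\
|q|^2=|\zeta|^2+\lambda^2\rho^2+\kappa^2\rho-D(\lambda\rho),\label{eq:split}\\
|q-\kappa\Gamma|^2+|\Gamma'|^2+\kappa^2a^4+\frac{a^2}{r^2}\lesssim e,\qquad
|q|^2\lesssim e+\kappa^2\rho.\label{eq:point}
\end{gather}
Note also that $g^2+p^2=a^2|\zeta|^2$ and $y^2a^2=\rho+\rho^2$.

The scaling $q\mapsto\kappa^{-1}q(t/\kappa^2,r/\kappa)$ preserves \eqref{eq:q} and
brings the parameter $\kappa$ to $1$. All our definitions are covariant under it,
so we may take $\kappa=1$ whenever a single filter is involved. In that case,
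integrating \eqref{eq:split} gives
\begin{equation}\label{eq:weight}
\int_4^\infty\omega\,(\rho+e)\dd V\lesssim\int_4^\infty\omega|q|^2\dd V
\qquad\text{if }\omega\ge0\text{ and }\omega'\ge-\frac\omega2 .
\end{equation}

\subsection{Mass above a given frequency}
In view of \eqref{eq:split}, we introduce
\[
K_\kappa(t)=M_0-\kappa^2\int_{4/\kappa}^\infty\rho_\kappa\dd V .
\]

\begin{lemma}[Size of $K_\kappa$]\label{lem:K}
We have $K_\kappa\approx\cK^1_\kappa(q)$, and
\begin{equation}\label{eq:hardy}
\int_0^\infty\min\big(1,(\kappa r)^{-2}\big)|q|^2\dd V\lesssim K_\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa=1$ and $K=K_1$. For radial $u\in H^1(\R^3)$, set
\[
G(u)=\|q-u\|_{L^2}^2+\|\nabla u\|_{L^2}^2+\|u\|_{L^4}^4 .
\]
Then $\inf G\approx\cK^1_1(q)$. The lower bound follows from the triangle
inequality. For the upper bound, let $u$ be the pointwise projection of
$\mathrm e^{\Delta}q$ onto the unit disc, and use Jensen's inequality, since
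$\min(z^4,z^2)$ is comparable to a convex function. By Hardy's inequality, the
left hand side of \eqref{eq:hardy} is $\lesssim G(u)$ for every $u$. So it suffices
to show that $K\approx\inf G$.

By \eqref{eq:split},
\[
K=\int_0^4|q|^2\dd V+\int_4^\infty(|\zeta|^2+\lambda^2\rho^2)\dd V+12\rho(4).
\]
Hardy's inequality for $\Gamma$ and the bound $\rho\le a^2+\rho^2$ give
$\int_4^\infty e\dd V\lesssim K$. By \eqref{eq:point}, the function
$u(r)=\Gamma(\max(r,4))$ therefore satisfies $G(u)\lesssim K$.

For the converse, \eqref{eq:alg} and \eqref{eq:split} give
\[
\RE\big(\bar q(q-\Gamma)\big)=|\zeta|^2+\lambda^2\rho^2+\frac{\rho-\log y}r
-D\Big(\lambda\rho-\frac12\log y\Big).
\]
Since $0\le\rho-\log y\le\rho^2$, we infer
\begin{equation}\label{eq:K2}
K\approx\int_0^4|q|^2\dd V+\RE\int_4^\infty\bar q(q-\Gamma)\dd V,
\end{equation}
where both terms are nonnegative. Fix $u$ and write $G=G(u)$. The first term is
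$\lesssim G$. In the second one, replacing the factor $\bar q$ by $\bar u$ costs
$O(\sqrt{GK})$. We then use $r(q-\Gamma)=-(r\Gamma)'+r\bar q\Gamma^2$. We have
\[
-\RE\int_4^\infty r\bar u\,(r\Gamma)'\dd r
=\RE\int_4^\infty(r\bar u)'\,r(\Gamma-u)\dd r+16\RE(\bar u\Gamma)(4)-8|u(4)|^2,
\]
which is $\lesssim G+\sqrt{GK}$, and
\[
\int_4^\infty|u||q|a^2\dd V\le\int_4^\infty\big(|u||q-u|a+|u|^2a^2\big)\dd V
\lesssim G^{3/4}K^{1/4}+\sqrt{GK}.
\]
Hence $K\lesssim G$.
\end{proof}

\subsection{Truncated momentum}
The next lemma says that the momentum $\kappa p_\kappa$ only sees the mass near
frequency $\kappa$, in the sense that it is summable over $\kappa$.

\begin{lemma}[Summability of the momenta]\label{lem:mu}
For each $t$, there exist numbers $\mu_\kappa(t)\ge0$ such that
\begin{equation}\label{eq:mu1}
\kappa\left|\int wp_\kappa\dd V\right|\lesssim\mu_\kappa(t)
\end{equation}
whenever $w=0$ on $[0,4/\kappa]$ and $|w|+r|w'|\lesssim1$, and such that for all $\nu$,
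\begin{equation}\label{eq:mu2}
\sum_{\kappa\ge\nu}\mu_\kappa(t)\lesssim\sum_{\nu_1\le\nu}\Big(\frac{\nu_1}\nu\Big)^{1/2}K_{\nu_1}(t).
\end{equation}
\end{lemma}

\begin{proof}
The function $A(r,\kappa)=\int_r^\infty\bar q\Gamma_\kappa\dd r_1$ is holomorphic
in the half-plane $\RE\kappa>1/r$. By \eqref{eq:mod},
$\RE(\bar q\Gamma)=\rho\RE\lambda-\frac12(\log y)'$, so $\RE A\ge0$. By
\eqref{eq:int}, $\kappa A\to\int_r^\infty|q|^2\dd r_1$ as $\kappa\to+\infty$.
Herglotz's theorem provides a positive measure $n_r$ on $\R$ with
\[
A(r,\kappa)=\int_\R\frac{\mathrm dn_r(\xi)}{\lambda-i\xi},\qquad
n_r(\R)=\int_r^\infty|q|^2\dd r_1 .
\]
We set
\[
n=\int_0^\infty n_r\,2r\dd r,\qquad
\mu_\kappa(t)=\int_\R\min\Big(\frac{|\xi|}\kappa,\frac\kappa{|\xi|}\Big)\dd n(\xi).
\]
Since $\int wp_\kappa\dd V=\int(wr^2)'\IM A\dd r$, and $\lambda\approx\kappa$ on the
support of $w$, we get \eqref{eq:mu1}.

Next, take $\kappa=1$. For $r\ge4$,
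\[
\int\frac{\xi^2\dd n_r}{\lambda^2+\xi^2}=n_r(\R)-\lambda\RE A
=\RE\int_r^\infty\bar q(q-\Gamma)\dd r_1+\frac{\RE A}r,
\]
and $\RE A\lesssim n_r(\R)$. We integrate against $2r\dd r$, and for $r\le4$ we use
the total mass of $n_r$. The first term on the right hand side gives
$\RE\int_4^\infty(r^2-16)\bar q(q-\Gamma)\dd r$. By \eqref{eq:K2},
\eqref{eq:point} and \eqref{eq:hardy},
\[
\int\min(|\xi|,1)^2\dd n\lesssim K_1+\int_0^\infty\min\Big(1,\frac1r\Big)|q|^2\dd V
\lesssim\sum_{\nu_1\le1}\nu_1K_{\nu_1}.
\]
The rescaled versions of this bound imply \eqref{eq:mu2}, because
\[
\sum_{\kappa\ge\nu}\min\Big(\frac{|\xi|}\kappa,\frac\kappa{|\xi|}\Big)
\lesssim\min\Big(\frac{|\xi|}\nu,1\Big)
\lesssim\sum_{\kappa\le\nu}\frac\kappa\nu\min\Big(\frac{|\xi|}\kappa,1\Big)^2.\qedhere
\]
\end{proof}

\subsection{Balance laws}
Let $\kappa=1$. We define the stress and the source density by
\[
S=2|\zeta|^2-g^2+p^2+\lambda^2\rho^2+\frac\rho{r^2}\approx e,\qquad \fs=\frac{yae}r .
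\]

\begin{proposition}[Balance laws]\label{prop:laws}
For $r\ge4$, we have
\begin{align}
\partial_t\rho+2D(yp)&=F_1,\label{eq:mass}\\
\partial_tp+D\big(g'+S+F_3\big)&=\frac{2a^4}r+F_2.\label{eq:mom}
\end{align}
The errors satisfy $|F_1|+|F_2|\lesssim yU+\fs$ and $|F_3|\le U+a^5/r$, for a
function $U\ge0$ such that
\begin{equation}\label{eq:U}
\int_4^\infty(\omega y+|\omega'|)\,U\dd r\lesssim\int_4^\infty\omega\,\fs\dd r
\end{equation}
for every locally Lipschitz $\omega\ge0$ of polynomial growth with
$\omega'\ge-\omega/4$.
\end{proposition}

\begin{proof}
Let $\mathcal B=i(b_0+b_1\Gamma+b_2\Gamma^2)$, where
\[
b_0=-Dq-\lambda q,\qquad b_1=1-2|q|^2,\qquad b_2=\lambda\bar q-D\bar q .
\]
In dimension one, the Lax pair would give $\partial_t\Gamma=\mathcal B$. Here we
set $H=\partial_t\Gamma-\mathcal B$. By \eqref{eq:ric},
$H'-(\lambda+2\bar q\Gamma)H$ is a polynomial in $\Gamma$, in which the
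coefficients of $1$, $\Gamma$ and $\Gamma^2$ are
\[
-\partial_tq+i(\lambda b_0+qb_1-b_0'),\quad i(2\bar qb_0+2qb_2-b_1'),\quad
\partial_t\bar q+i(\bar qb_1-\lambda b_2-b_2').
\]
When we insert \eqref{eq:q}, all the derivatives of $q$ cancel, and we find
\begin{equation}\label{eq:H}
H'=(\lambda+2\bar q\Gamma)H-\frac{8i}r|q|^2\Gamma+i\Big(\frac4r-\frac6{r^2}\Big)\bar q\Gamma^2 .
\end{equation}
Both $D(yp)$ and $-y^2\RE(\bar\Gamma\mathcal B)$ are equal to
$y\big(\IM(\Gamma D\bar q)+\lambda(1+2\rho)p\big)$. This gives \eqref{eq:mass},
with $F_1=2y^2\RE(\bar\Gamma H)$. For $P=\bar q\Gamma$, we have
$P'=\bar q'\Gamma+\lambda P-|q|^2+P^2$, and
\begin{align*}
\partial_tP-\bar qH
&=i\Big(-D(\bar q'\Gamma+|q|^2)+\lambda P'+(1-\lambda^2)P-\frac2rP^2\Big)\\
&=-iD\big(P'+2|q|^2-2\lambda P-P^2\big)-\frac{2i}rP^2 .
\end{align*}
By \eqref{eq:alg} and \eqref{eq:split}, the last expression under $D$ has real
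part $g'+S$. Hence
\begin{equation}\label{eq:mom0}
\partial_tp+D(g'+S)=-\frac2r\RE (P^2)+\IM(\bar qH).
\end{equation}

We now extract the leading part of $H$, by writing $H=\frac{4i}ra^2\Gamma+h$. By
\eqref{eq:point}, each of $q-\Gamma$, $\Gamma'$, $a^2$ and $a/r$ is $O(\sqrt e)$.
The terms of the form $a^2\Gamma/r$ cancel in \eqref{eq:H}, and we get
\[
h'=(\lambda+2\bar q\Gamma)h+\cD,\qquad|\cD|\lesssim\frac{ae+a^2\sqrt e}r .
\]
Since $(y\bar\Gamma)'=-y(1+a^2)\bar\zeta$, this implies
\[
\bar qh=2\lambda y^2\bar\Gamma h-(y\bar\Gamma h)'+y\bar\Gamma\cD .
\]
The right hand side of \eqref{eq:mom0} equals
$\frac2ra^4-\frac2r\RE\big((P-a^2)^2\big)+\IM(\bar qh)$, and
$P-a^2=O(a\sqrt e)$. So \eqref{eq:mom} holds with $F_3=y\IM(\bar\Gamma h)$, and
\[
|F_1|+|F_2|\lesssim y^2a|h|+\fs .
\]

It remains to find $U$ satisfying \eqref{eq:U} and $ya|h|\le U+a^5/r$. Split
$\cD=\cD_1+\cD_2$, with $|\cD_1|\lesssim ae/r$ and $|\cD_2|\lesssim a^2\sqrt e/r$,
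and split $h=h_1+h_2$ accordingly, with $h_j$ decaying at infinity. By
\eqref{eq:alg},
\[
(y|h_j|)'\ge\lambda(1+2\rho)\,y|h_j|-y|\cD_j|\ge\frac34y\cdot y|h_j|-y|\cD_j| .
\]
Let $U=y|h_1|+r^{1/4}(y|h_2|)^{5/4}$. Young's inequality gives
$ya|h|\le U+a^5/r$. Moreover,
$r^{1/4}|\cD_2|^{5/4}\lesssim a^{5/2}e^{5/8}/r\le ae/r$, so by Young's inequality
again,
\[
U'\ge\frac34yU-C\fs .
\]
We multiply by $\omega$ and integrate by parts. The boundary term has a good sign,
and $\omega'+\frac34\omega y\ge|\omega'|+\frac14\omega y$, which proves \eqref{eq:U}.
\end{proof}

\section{Analysis of the core}\label{sec:core}

\subsection{Definition}
We fix a time interval $[0,T]$ and a small parameter $\eps$. No constant will
depend on $T$. We write
\[
m_\kappa=\sup_{0\le t\le T}K_\kappa(t)\le M_0,\qquad\mu_\kappa=\mu_\kappa(0)+\mu_\kappa(T).
\]
Let $\chi\ge0$ be smooth, zero on $(-\infty,1]$, equal to a multiple of $X^{-9/2}$
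for $X\ge2$, and such that $\int\chi^2=1$. The local mass is
\[
M(t,R)=\int_0^\infty\varphi\Big(\frac rR\Big)|q(t,r)|^2\dd V,\qquad
\varphi(X)=\int_X^\infty\chi^2\approx(1+X)^{-8}.
\]
It is nondecreasing in $R$, and we set $M(t,0)=0$. Let $R^0_\nu(t)$ be the largest
$R\ge0$ such that $M(t,R)\ge\nu^2R^3$. Equality holds at this radius, and
$R^0_\nu$ is upper semicontinuous. The radius of the core at level $\nu$ is
\[
R_\nu(t)=\max\Big(\frac1\nu,\ \max_{0\le t_1\le T}\big(R^0_\nu(t_1)-\eps\nu|t-t_1|\big)\Big).
\]
Let $\cA_\nu=\{t\in[0,T]:R_\nu(t)>1/\nu\}$. The function $R_\nu$ is Lipschitz, with
$|\dot R_\nu|\le\eps\nu\mathbf 1_{\cA_\nu}$ almost everywhere. We call $t_1$ a
\emph{contact time} if $R_\nu(t_1)=R_\nu^0(t_1)>1/\nu$. For $t\in\cA_\nu$, any $t_1$
achieving the inner maximum is a contact time.

We measure the size of the core by
\[
\cZ_\nu=m_\nu+\int_0^Tz_\nu(t)\dd t,\qquad
z_\nu(t)=\begin{cases}\nu^3R_\nu(t)^2&\text{if }t\in\cA_\nu,\\
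\nu^2M(t,1/\nu)&\text{otherwise.}\end{cases}
\]
Like $m_\kappa$ and $\mu_\kappa$, the quantity $\cZ_\nu$ scales as a mass. We have
$\sup_\nu\cZ_\nu<\infty$. Indeed $z_\nu\le\nu+\nu^{5/3}M_0^{2/3}$, while for large
$\nu$ the set $\cA_\nu$ is empty and $z_\nu\lesssim\|q\|_{L^\infty}^2/\nu$.

For a nonnegative sequence $(c_\nu)$, we define its envelope by
\[
c^*_\nu=\sum_{\nu_1}\min\Big(\frac\nu{\nu_1},\frac{\nu_1}\nu\Big)^{1/8}c_{\nu_1},
\qquad\text{so that}\quad2^{-1/8}c^*_\nu\le c^*_{2\nu}\le2^{1/8}c^*_\nu .
\]

\subsection{Elementary bounds}

\begin{lemma}[Properties of the core]\label{lem:core}
For all $t\in[0,T]$,
\begin{gather}
R_{2\nu}\le2^{-2/3}R_\nu,\qquad M(t,R)\le\nu^2R^3\ \text{ for }R\ge R_\nu,\label{eq:lac}\\
M(t,R_\nu)\le\frac{R_\nu}\nu z_\nu,\qquad M(t,R_\nu)\lesssim\sqrt{K_\nu(t)\,m_\nu}\le m_\nu.\label{eq:MR}
\end{gather}
Moreover, for every $R>0$ there exists $\nu_1\ge1/(2R)$ such that
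\begin{equation}\label{eq:Mz}
M(t,R)\le4R\,z_{\nu_1}(t)/\nu_1 .
\end{equation}
\end{lemma}

\begin{proof}
If $M(t,R)\ge4\nu^2R^3$, then $M(t,2^{2/3}R)\ge\nu^2(2^{2/3}R)^3$. So
$R^0_{2\nu}\le2^{-2/3}R^0_\nu$. With the definitions, this gives \eqref{eq:lac} and
the first bound in \eqref{eq:MR}.

For $t\notin\cA_\nu$, the second bound follows from \eqref{eq:hardy}. In general,
we distinguish $|q|\ge\nu$ from $|q|<\nu$, and Lemma~\ref{lem:K} gives
\[
M(t,R)\lesssim K_\nu(t)+\sqrt{\nu^2R^3K_\nu(t)} .
\]
At a contact time, this forces $\nu^2R_\nu^3\lesssim m_\nu$. The latter bound
therefore holds on all of $\cA_\nu$, and \eqref{eq:MR} follows.

Finally, choose $\nu_1$ with $R_{2\nu_1}\le R<R_{\nu_1}$, so that
$R\ge1/(2\nu_1)$. If $t\in\cA_{\nu_1}$, then $M(t,R)\le4\nu_1^2R^3$. Otherwise,
$M(t,R)\le z_{\nu_1}/\nu_1^2$. In both cases \eqref{eq:Mz} holds.
\end{proof}

\section{Morawetz estimates outside the core}\label{sec:morawetz}

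Until Proposition~\ref{prop:flux}, we take $\kappa=1$ and write $\mu=\mu_1$. The
level $\nu$ is smaller than a suitable absolute constant, so all the radii
involved are large. In particular, \eqref{eq:weight} applies to the weights
$\varphi(r/R)$ and $(1+r/R)^{-4}$, and
\begin{equation}\label{eq:loc}
\int_4^{2R}(\rho+e)\dd V\lesssim M(t,R).
\end{equation}
Our goal is to bound the source outside the core,
\[
\cS(\nu)=\int_0^T\!\!\int_{R_\nu}^\infty\fs\dd V\dd t .
\]
We use the auxiliary quantities
\[
\cF(\nu)=\int_0^T\!\!\int_{R_{2\nu}}^{R_\nu}\frac er\dd V\dd t,\qquad
\cG(\nu)=\sum_{\nu_1\le\nu}\nu_1^{1/4}\cF(\nu_1)<\infty .
\]

\subsection{Morawetz estimate with a moving weight}
Let $\chi_0$ be smooth and nondecreasing, with $\chi_0=0$ on $[0,1]$ and $\chi_0=1$
on $[2,\infty)$. For $\eta\le\frac12$, define
\[
W_\eta(X)=\int_0^X\chi_0(u/\eta)^2\,u^{1/4}(1+u)^{-25/4}\dd u .
\]

\begin{lemma}[Morawetz estimate]\label{lem:virial}
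Assume that $\nu/\eta^2$ is small. Let $R\ge R_\nu$ be a Lipschitz function on
$[0,T]$, and let $w=W_\eta(r/R(t))$. Then
\[
\int_0^T\!\!\int w'e\dd V\dd t\lesssim\mu+\cS(\nu/\eta^2)+\eta^{1/8}\nu\cZ^*_\nu
+\nu^2\int_0^T\dot R^2R^2\dd t .
\]
\end{lemma}

\begin{proof}
Write $X=r/R$. By \eqref{eq:mom}, and \eqref{eq:U} with $\omega=wr^2$,
\[
\frac{\mathrm d}{\mathrm dt}\int wp\dd V\ge\int w'\Big(g'+S-\frac er\Big)\dd V
-|\dot R|\int Xw'|p|\dd V-C\int w\,\fs\dd V .
\]
After integration in time, the left hand side is $O(\mu)$ by \eqref{eq:mu1}. The
last term is $O(\cS(\nu/\eta^2))$, since $\eta R\ge R_{\nu/\eta^2}$ by
\eqref{eq:lac}.

\smallskip
$\bullet$ \emph{Main term.} Let $B=1+rw''/w'$. Since $g=-\frac12(\log y)'$,
integrations by parts give
\[
\int w'g'\dd V=-\int w'(B+1)\frac gr\dd V,\qquad
\int w'\frac gr\dd V=\int w'B\frac{\log y}{2r^2}\dd V .
\]
Hence $\int w'(g'+S)\dd V=\int w'Q\dd V$, where
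\[
Q=S-B\frac gr-B\frac{\log y}{2r^2}.
\]
For $X\ge2\eta$, we have $-5\le B\le\frac54$. If $a\le\frac13$, we use
$a^2\le\log y\le\rho$ to get
\[
Q\ge\frac{17}9|\zeta|^2-|B|\,|\zeta|\frac{\sqrt{\log y}}r
+\Big(1-\frac B2\Big)\frac{\log y}{r^2}+\lambda^2\rho^2\gtrsim e,
\]
because $B^2<\frac{68}9(1-\frac B2)$ on $[-5,\frac54]$ and $\log y\approx\rho$. If
$a\ge\frac13$, then $Q=S+O(e/r)\gtrsim e$.

For $\eta\le X\le2\eta$, we only have $Q\ge ce-C(1+B^2)\rho/r^2$, but
$w'(1+B^2)\lesssim\eta^{1/4}/R$ there. By \eqref{eq:loc}, and since $r$ is large,
\[
\int w'\Big(g'+S-\frac er\Big)\dd V\ge c\int w'e\dd V-C\eta^{5/4}\frac{M(t,\eta R)}{(\eta R)^3}.
\]
We apply \eqref{eq:Mz} at the radius $\eta R$. With $\nu_2=\nu/\eta$, we have
$1/(\eta R)\le\min(2\nu_1,\nu_2)$, so
\[
\frac{M(t,\eta R)}{(\eta R)^3}\lesssim\nu_2\sum_{\nu_1}
\min\Big(\frac{\nu_1}{\nu_2},\frac{\nu_2}{\nu_1}\Big)z_{\nu_1}(t).
\]
The time integral of the error is therefore
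$\lesssim\eta^{1/4}\nu\cZ^*_{\nu/\eta}\le\eta^{1/8}\nu\cZ^*_\nu$.

\smallskip
$\bullet$ \emph{Motion of the weight.} We have
$|\dot R|X|p|\le\frac c2e+C\dot R^2X^2\rho$. By \eqref{eq:weight} and
\eqref{eq:lac},
\[
\int X^2w'\rho\dd V\lesssim\frac1R\int(1+X)^{-4}|q|^2\dd V\lesssim\nu^2R^2.\qedhere
\]
\end{proof}

\subsection{Interaction estimate}
The source $\fs$ differs from $e/r$ by the factor $ya$, which is unbounded. We now
show that this factor is small on average.

\begin{lemma}[Interaction estimate]\label{lem:inter}
For small $\nu$, we have $\cS(\nu)\lesssim\cG(16\nu)+\nu^{5/4}\cZ^*_\nu$.
\end{lemma}

\begin{proof}
\emph{Step 1: a differential inequality.} Fix $L$, and consider times such that
$R_{2\nu}\le3L$. Then $1/L\lesssim\nu$, and by \eqref{eq:loc} and \eqref{eq:lac},
\begin{equation}\label{eq:light}
\int_r^{2r}(\rho+e)\dd r_1\lesssim\nu^2r,\qquad r\ge L/2 .
\end{equation}
In this step, integrals are taken over $r\ge L/2$. Let $\omega=\chi_0(2r/L)$,
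$\ell=(L/r)^3$, and
\[
\fm(r)=\int_{L/2}^r\omega\rho\dd r_1,\quad\fp(r)=\int_r^\infty\ell p\dd r_1,\quad
\cI=\int\omega\rho\,\fp\dd r=\int\fm\,\ell p\dd r .
\]
Set also $E=\int\frac Lr\,e\dd r$. By \eqref{eq:light} and the Cauchy--Schwarz
inequality,
\begin{equation}\label{eq:mp}
\fm\lesssim\nu^2r\omega,\qquad|\fp|\lesssim\nu^2r\ell,\qquad
|\fp(r)|\le\int_r^\infty\ell y|p|\dd r_1\lesssim\nu\Big(\frac Lr\Big)^2\sqrt{LE}.
\end{equation}
Using $\rho\le\sqrt e$ for the first bound below, we infer
\begin{equation}\label{eq:Ibound}
|\cI|\lesssim\nu LE,\qquad L|\cI|\lesssim\nu^2\int\Big(\frac Lr\Big)^4(\rho+e)\dd V .
\end{equation}
With $\Sigma=g'+S+F_3$, Proposition~\ref{prop:laws} gives
\begin{align*}
\frac{\mathrm d\cI}{\mathrm dt}&=\int\omega\ell\,(\rho\Sigma-2yp^2)\dd r
+\int\Big(2\omega'-\frac{4\omega}r\Big)\fp\,yp\dd r\\
&\quad+\int\frac{\fm\ell}r\,(2a^4-5\Sigma)\dd r+\int(\omega\fp F_1+\fm\ell F_2)\dd r .
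\end{align*}
We integrate by parts the two terms containing $g'$. This produces
$2\int\omega\ell yg^2\dd r$, and errors bounded by
\[
\int\frac\ell r\,(\rho+\nu^2)|g|\dd r\lesssim\nu E,
\]
since $\rho|g|\le e$ and $|g|\le re$. By \eqref{eq:mp}, the second integral and the
contributions of $a^4$ and $S$ to the third one are $O(\nu^2E)$. By \eqref{eq:mp}
and \eqref{eq:U}, the terms containing $F_1$, $F_2$ or $F_3$ are bounded by
\[
\int(1+\nu^2r)\,\omega\ell\,(yU+\fs)\dd r\lesssim\int(1+\nu^2r)\,\omega\ell\,\fs\dd r
\lesssim\nu\int\omega\ell\,yae\dd r .
\]
The remaining term is coercive:
\[
\rho S-2yp^2+2yg^2=y\big((4-a^2)g^2+a^2p^2\big)+\lambda^2\rho^3+\frac{\rho^2}{r^2}
\gtrsim ya^4e .
\]
Since $ya\lesssim1+ya^4$ and $\nu$ is small, we obtain
\[
c\int\omega\ell\,ya^4e\dd r\le\frac{\mathrm d\cI}{\mathrm dt}+C\nu E .
\]
Now $ya\lesssim\nu^{1/4}+\nu^{-3/4}ya^4$, so
\begin{equation}\label{eq:box}
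c\int_L^{2L}\fs\dd V\le\nu^{-3/4}L\frac{\mathrm d\cI}{\mathrm dt}+C\nu^{1/4}LE .
\end{equation}

\emph{Step 2: summation.} Let $\mathcal T_L$ be the set of times at which
$[L,2L]$ meets $[R_{2\nu},R_\nu]$, and let
$\vartheta_L(t)=(1-\operatorname{dist}(t,\mathcal T_L)/L)_+$. On the support of
$\vartheta_L$, we have $R_{2\nu}/3\le L\le2R_\nu$. We multiply \eqref{eq:box} by
$\vartheta_L$, integrate over $[0,T]$, use \eqref{eq:Ibound}, and sum over $L$. As
$LE=\int_{L/2}^\infty(L/r)^2\frac er\dd V$, this gives
\begin{align*}
\int_0^T\!\!\int_{R_{2\nu}}^{R_\nu}\fs\dd V\dd t&\lesssim\nu^{1/4}\int_0^T\!\!\int_{R_{2\nu}/6}^\infty
\min\Big(1,\frac{R_\nu}r\Big)^2\frac er\dd V\dd t\\
&\quad+\nu^{5/4}\sum_{t\in\{0,T\}}\int_4^\infty\Big(1+\frac r{R_\nu}\Big)^{-4}(\rho+e)\dd V .
\end{align*}
We split these integrals over the intervals $[R_{2\nu_1},R_{\nu_1}]$, and note that
$R_{2\nu}/6\ge R_{32\nu}$. By \eqref{eq:lac}, \eqref{eq:weight} and \eqref{eq:MR},
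the right hand side is
\[
\lesssim\nu^{1/4}\sum_{\nu_1\le16\nu}\Big(\frac{\nu_1}\nu\Big)^{4/3}\cF(\nu_1)+\nu^{5/4}m^*_\nu .
\]
The lemma follows by summing this bound over all levels $\le\nu$.
\end{proof}

\subsection{Absorbing the source}

\begin{lemma}[Source outside the core]\label{lem:source}
For small $\nu$, we have $\cS(\nu)\lesssim\nu^{1/5}(\mu+\nu\cZ^*_\nu)$.
\end{lemma}

\begin{proof}
By \eqref{eq:loc} and \eqref{eq:lac},
\begin{equation}\label{eq:vol}
\int_{R_{2\nu}}^R\frac er\dd V\lesssim\nu^2R^2\qquad\text{for }R\ge R_{2\nu}.
\end{equation}
Using this on $\cA_\nu$, and \eqref{eq:loc} at the other times, we get the crude
bound $\cF(\nu)\lesssim\cZ_\nu/\nu$.

To improve it, let $J=\log_2(1/\nu)$ and $R^{(j)}=\max(2^{-j}R_\nu,R_{2\nu})$. The
intervals $[R^{(j)},2R^{(j)}]$, $1\le j\le J$, cover $[R^{(J)},R_\nu]$. We apply
Lemma~\ref{lem:virial} to each $R^{(j)}$, at level $2\nu$ and with
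$\eta=\frac12$. The last term in that lemma is then
$\lesssim\nu(\cZ_\nu+\cZ_{2\nu})$. The remaining interval $[R_{2\nu},R^{(J)}]$ is
a single point unless $t\in\cA_\nu$ and $R^{(J)}=\nu R_\nu$. By \eqref{eq:vol}, it
contributes $O(\nu\cZ_\nu)$. Thus
\[
\cF(\nu)\lesssim\log(1/\nu)\big(\mu+\cS(8\nu)+\nu\cZ^*_\nu\big).
\]
Together with Lemma~\ref{lem:inter}, this yields, for small $\nu$,
\begin{equation}\label{eq:rec}
\cG(\nu)\le C_1\nu^{1/5}\big(\mu+\nu\cZ^*_\nu+\cG(2^7\nu)\big).
\end{equation}
Fix a small $\nu_0$ with $C_1\nu_0^{1/5}\le2^{-9}$. The crude bound gives
$\cG(2^7\nu_0)\le\cG(\nu_0)+C\cZ^*_{\nu_0}$, and $\cG(\nu_0)$ is finite. So
\eqref{eq:rec} provides an absolute constant $C_2\ge1$ such that
\[
\cG(\nu)\le C_2(\mu+\nu\cZ^*_\nu)
\]
for $\nu_0\le\nu\le2^7\nu_0$. By \eqref{eq:rec} and downward induction, the same
bound holds for all $\nu\le\nu_0$. We insert it once more into \eqref{eq:rec}, and
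conclude by Lemma~\ref{lem:inter}.
\end{proof}

From now on, we set
\[
\eta=\eps^{16},\qquad\delta=\eps^{250},
\]
and we return to general $\kappa$.

\begin{proposition}[Flux outside the core]\label{prop:flux}
Let $\nu$ be arbitrary, and let $R$ be either $R_\nu$ or a constant
$\ge\max_tR_\nu$. Let $w=W_\eta(r/R)$ and
$\phi_\kappa(t)=\kappa\int w'e_\kappa\dd V$. Then, for all $\kappa\ge\nu/\delta$,
\begin{equation}\label{eq:flux}
\int_0^T\phi_\kappa\dd t\lesssim\mu_\kappa+\eps^2\frac\nu\kappa\cZ^*_\nu .
\end{equation}
\end{proposition}

\begin{proof}
By scaling, take $\kappa=1$ and $\nu\le\delta$. In Lemma~\ref{lem:virial}, we have
$\eta^{1/8}=\eps^2$ and $\nu^2\int\dot R^2R^2\le\eps^2\nu\cZ_\nu$. By
Lemma~\ref{lem:source},
$\cS(\nu/\eta^2)\lesssim\mu+\eta^{-3}\delta^{1/5}\nu\cZ^*_\nu$, and
$\eta^{-3}\delta^{1/5}=\eps^2$.
\end{proof}

\section{Transfer of mass to high frequencies}\label{sec:transfer}

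We keep the notation of Proposition~\ref{prop:flux}, and write $X=r/R$ and
$\kappa_0=\nu/\delta$.

\subsection{Size of the core}

\begin{lemma}[Half a derivative near the core]\label{lem:half}
At each time, the function $v=\chi(r/R)\,rq$, extended by zero to $\R$, satisfies
\[
\frac1R\|v\|^2_{\dot H^{1/2}(\R)}\lesssim\frac\nu RM(t,R)+\frac{\phi_{\kappa_0}}\delta
+\sum_{\kappa\ge\kappa_0}\phi_\kappa .
\]
\end{lemma}

\begin{proof}
For $\kappa\ge\kappa_0$, we write
$v=\chi r(q-\kappa\Gamma_\kappa)+\kappa\chi r\Gamma_\kappa$. By \eqref{eq:point},
\[
\int\min\Big(\frac{|\xi|}\kappa,1\Big)^2|\hat v|^2\dd\xi
\lesssim\|\chi r(q-\kappa\Gamma_\kappa)\|_{L^2(\R)}^2+\|(\chi r\Gamma_\kappa)'\|_{L^2(\R)}^2
\lesssim\frac R\kappa\phi_\kappa .
\]
We conclude with $\|v\|_{L^2(\R)}^2\lesssim M(t,R)$ and
\[
|\xi|\lesssim\nu+\frac{\kappa_0}\delta\min\Big(\frac{|\xi|}{\kappa_0},1\Big)^2
+\sum_{\kappa\ge\kappa_0}\kappa\min\Big(\frac{|\xi|}\kappa,1\Big)^2.\qedhere
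\]
\end{proof}

In the rest of this section, $R=R_\nu$. Recall that
$e_\kappa\ge\kappa^2\rho_\kappa^2+\rho_\kappa/r^2$, and that $R=1/\nu$ outside
$\cA_\nu$. Hence, for any $0<\tau\le1$,
\begin{equation}\label{eq:cold}
\kappa_0^2\rho_{\kappa_0}\le\tau\nu^2\mathbf 1_{\cA_\nu}+\frac{1+X^2}{\tau\delta^2}\,e_{\kappa_0}.
\end{equation}

\begin{proposition}[Size of the core]\label{prop:core}
If $\eps$ is small, then for every $\nu$,
\[
\cZ_\nu\lesssim\eps^{-1}m^*_\nu+\eps^{1/2}\cZ^*_\nu+C_\eps\,\mu_{\nu/\delta}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the mass in the core.} We have
\[
M(t,R)\le M(t,\eps R)+\int_{\eps R}^\infty\varphi(X)|q|^2\dd V .
\]
If $\eps R\le R_{\nu/\eps}$, then \eqref{eq:MR} and \eqref{eq:lac} give
$\frac\nu RM(t,\eps R)\le\eps^{5/3}z_{\nu/\eps}$. Otherwise, $t\in\cA_\nu$ and
$M(t,\eps R)\le\eps\nu^2R^3$. For the integral, we use \eqref{eq:point},
\eqref{eq:cold}, and the bound $(1+X^2)\varphi(X)\lesssim\eps^{-1/4}W_\eta'(X)$,
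valid for $X\ge\eps$. This gives
\begin{equation}\label{eq:static}
\frac\nu RM(t,R)\lesssim(\tau+\eps)\nu^3R^2\mathbf 1_{\cA_\nu}+\frac Y\tau,
\end{equation}
where
\[
Y=\eps^{5/3}z_{\nu/\eps}+\eps^{-1/4}\frac{\phi_{\kappa_0}}\delta+\sum_{\kappa\ge\kappa_0}\phi_\kappa .
\]
By \eqref{eq:flux} and \eqref{eq:mu2},
\begin{equation}\label{eq:Y}
\int_0^TY\dd t\lesssim m^*_\nu+\eps^{3/2}\cZ^*_\nu+C_\eps\,\mu_{\kappa_0}.
\end{equation}
For $t\notin\cA_\nu$, \eqref{eq:static} with $\tau=1$ reads $z_\nu\lesssim Y$. It
remains to consider $\cA_\nu$.

\smallskip
\emph{Step 2: covering $\cA_\nu$.} To each contact time $t$, we attach the closed
interval of center $t$ and radius $R(t)/\nu$. Vitali's lemma gives finitely many
of these intervals, $I_k$, pairwise disjoint, with centers $t_k$ and radii
$r_k/\nu$, where $r_k=R(t_k)$. They are such that the interval attached to any
contact time $t$ meets some $I_k$ with $R(t)\le2r_k$. So for every $t\in\cA_\nu$,
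there is $k$ with $R(t)\le2r_k$ and $|t-t_k|\le5r_k/(\eps\nu)$. Hence
\begin{equation}\label{eq:vitali}
\int_{\cA_\nu}z_\nu\dd t\lesssim\frac1\eps\sum_k\nu^2r_k^3,\qquad\text{and}\qquad
\nu^2r_k^3=M(t_k,r_k).
\end{equation}
At most one $I_k$ contains $0$, and for that one $\nu^2r_k^3\lesssim m_\nu$ by
\eqref{eq:MR}. For the others, the left half $I_k^-$ of $I_k$ lies in $[0,T]$, and
$R\approx r_k$ on it. The local conservation of mass gives
$\partial_tM=-\frac2R\IM\int\bar vv'\dd r$, and $|\partial_RM|\lesssim M/R$. By
Lemma~\ref{lem:half},
\[
\Big|\frac{\mathrm d}{\mathrm dt}M(t,R(t))\Big|\lesssim\frac\nu RM(t,R)+Y .
\]
We compare $M(t_k,r_k)$ with the mean of $M(t,R(t))$ over $I_k^-$, and use
\eqref{eq:static}:
\[
\nu^2r_k^3\lesssim\int_{I_k^-}\Big(\frac\nu RM(t,R)+Y\Big)\dd t
\lesssim(\tau+\eps)\nu^2r_k^3+\frac1\tau\int_{I_k^-}Y\dd t .
\]
If $\tau$ is a small absolute constant and $\eps\le\tau$, the first term on the
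right hand side is absorbed. We sum over $k$, and conclude by \eqref{eq:vitali}
and \eqref{eq:Y}.
\end{proof}

\subsection{Mass entering the core}

\begin{proposition}[Mass transfer]\label{prop:transfer}
For every $\nu$,
\[
m_{\nu/\delta}\lesssim K_{\nu/\delta}(0)+\sqrt{K_\nu(0)\,m_\nu}+\eps^{3/2}\cZ^*_\nu
+C_\eps\,\mu_{\nu/\delta}.
\]
\end{proposition}

\begin{proof}
By scaling, take $\kappa=\kappa_0=1$ and $\nu=\delta$. Consider the low frequency
mass outside the core, $\Theta(t)=\int(1-\varphi(X))\rho\dd V$. By the conservation
of mass,
\[
K_1(t)\le M_0-\Theta(t)\le K_1(0)+\int_4^\infty\varphi\Big(\frac r{R(0)}\Big)\rho(0,r)\dd V
+\int_0^T|\dot\Theta|\dd t .
\]
The middle term is $\lesssim\sqrt{K_\nu(0)m_\nu}$, by \eqref{eq:weight} and
\eqref{eq:MR}. By \eqref{eq:mass} and \eqref{eq:U},
\[
|\dot\Theta|\lesssim\frac1R\int\chi(X)^2\big(y|p|+\eps\delta X\rho\big)\dd V+\int_R^\infty\fs\dd V .
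\]
We have $y|p|\lesssim\eps^{1/2}\delta\rho+\eps^{-1/2}\delta^{-1}e$. We then use
\eqref{eq:cold} with $\tau=\eps$, together with $X^3\chi(X)^2\lesssim W_\eta'(X)$,
and find
\[
|\dot\Theta|\lesssim\eps^{3/2}z_\nu+\eps^{-1/2}\frac{\phi_1}\delta+\int_R^\infty\fs\dd V .
\]
The result follows from \eqref{eq:flux} and Lemma~\ref{lem:source}.
\end{proof}

\subsection{Hole filling}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $0<\theta_0\le\frac1{32}$. Given $N$, we set
\[
\alpha_\nu=\min\Big(\frac\nu N,\frac N\nu\Big)^{2\theta_0},\qquad[c]=\sum_\nu\alpha_\nu c_\nu .
\]
The sums $[m]$ and $[\cZ]$ are finite, and $[c^*]\lesssim[c]$ uniformly in
$\theta_0$. Since $\sum_{\nu\le\kappa}\alpha_\nu\gtrsim\alpha_\kappa/\theta_0$,
\eqref{eq:mu2} gives the gain
\[
[\mu]\lesssim\theta_0\sum_\nu\alpha_\nu\sum_{\kappa\ge\nu}\mu_\kappa\lesssim\theta_0[m].
\]
Assume that $\delta^{-2\theta_0}\le2$, so that
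$\alpha_{\nu/\delta}\approx\alpha_\nu$. For small $\eps$,
Proposition~\ref{prop:core} yields
$[\cZ]\lesssim(\eps^{-1}+C_\eps\theta_0)[m]$. Then
Proposition~\ref{prop:transfer} yields
\[
[m]\lesssim[K(0)]+\sqrt{[K(0)]\,[m]}+(\eps^{1/2}+C_\eps\theta_0)[m].
\]
We fix $\eps$ small, and then $\theta_0$ small. We obtain
$m_N\le[m]\lesssim[K(0)]$. Now, for $u\ge0$,
\[
\sum_\nu\alpha_\nu\min\Big(\frac u\nu,1\Big)^2\lesssim\frac1{\theta_0}\min\Big(\frac uN,1\Big)^{2\theta_0}.
\]
So Lemma~\ref{lem:K} gives \eqref{eq:main} for Schwartz data, $t'=0$ and $t\ge0$.
The general case follows by time translation, time reversal, and the continuity of
the flow in $H^1$.
\end{proof}

\section{Compactness and conclusion}\label{sec:conclusion}

The parameter $\eps$ is now fixed, and counts as an absolute constant.

\subsection{Space-time bounds}

\begin{lemma}[Bounds depending only on the mass]\label{lem:st}
Every radial $H^1$ solution with $\|f_0\|_{L^2}\le A$ satisfies
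\begin{align*}
\int_\R\int_{|x|\ge L}|\psi|^4\dd x\dd t&\le C_A\big(L^{-1}+L^{-3/2}\big)&&\text{for all }L,\\
\int_\R\int_{|x|\le L}|\psi|^3\dd x\dd t&\le C_AL^{1/4}&&\text{for }L\le1 .
\end{align*}
\end{lemma}

\begin{proof}
It suffices to consider Schwartz data, on $[0,T]$. Taking the supremum over $\nu$
in Proposition~\ref{prop:core} gives $\sup_\nu\cZ_\nu\lesssim M_0$. So by
\eqref{eq:Mz},
\begin{equation}\label{eq:KY}
\int_0^TM(t,L)\dd t\lesssim L^2M_0 .
\end{equation}
Let $\nu$ be the smallest dyadic number with $\nu L\ge1$ and $\nu^2L^3\ge M_0$.
Then $R_\nu\le L$, so Proposition~\ref{prop:flux} and Lemma~\ref{lem:half} apply
with $R=L$. With \eqref{eq:KY} and \eqref{eq:mu2}, they give
$\int_0^T\|v\|_{\dot H^{1/2}}^2\dd t\lesssim\nu L^2M_0$. On the line,
$\|v\|_{L^4}^4\lesssim\|v\|_{L^2}^2\|v\|^2_{\dot H^{1/2}}$, hence
\[
\int_0^T\!\!\int_{2L}^{4L}|q|^4\dd V\dd t\lesssim\nu M_0^2
\lesssim M_0^2\big(L^{-1}+M_0^{1/2}L^{-3/2}\big).
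\]
Summing over dyadic shells gives the first bound. For the second one, we apply the
Cauchy--Schwarz inequality and \eqref{eq:KY} on each shell before summing.
\end{proof}

\subsection{Limit solutions}

\begin{proof}[Proof of Theorem~\ref{thm:L2}]
The functional $\cK^\theta_N$ is continuous on $L^2$, and decreases pointwise to
zero as $N\to\infty$. So it tends to zero uniformly on compact sets, and
Proposition~\ref{prop:main} gives
\begin{equation}\label{eq:equi}
\sup_n\sup_{t\in\R}\cK^1_N(\psi_n(t))\longrightarrow0\quad\text{as }N\to\infty .
\end{equation}
Let $J_N$ be the convolution with a standard mollifier supported in $|x|\le1/N$.
Then $\|(1-J_N)u\|_{L^2}^2\lesssim\cK^1_N(u)$. For $L\ge1/N$, \eqref{eq:nls} gives
\[
\left|\frac{\mathrm d}{\mathrm dt}\int\chi_0\Big(\frac{|x|}{2L}\Big)|J_N\psi_n|^2\dd x\right|
\lesssim\frac NL\|f_{0,n}\|_{L^2}^2+\int_{|x|\ge L}|\psi_n|^4\dd x .
\]
We take $N$ large, then $L$ large, and use Lemma~\ref{lem:st}. The mass of
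$\psi_n(t)$ outside a large ball is thus small, uniformly in $n$ and $|t|\le T$.
By the Kolmogorov--Riesz criterion, the functions $\psi_n(t)$, $|t|\le T$, lie in a
compact subset of $L^2$.

For $u\in C_c^\infty(\R^3\setminus\{0\})$, the time derivative of
$\langle\psi_n,u\rangle$ is bounded in $L^{4/3}(-T,T)$. Such $u$ are dense in
$L^2$, so the Arzel\`a--Ascoli theorem gives a subsequence converging in
$C([-T,T];L^2)$ for every $T$. The convergence also holds in
$L^3([-T,T]\times\R^3)$, by Lemma~\ref{lem:st}: on $|x|\ge L$ we interpolate between
$L^2$ and $L^4$, and the contribution of $|x|\le L$ is uniformly small. So the limit
$\psi$ solves \eqref{eq:nls} and conserves mass. It also satisfies \eqref{eq:main}
and the bounds of Lemma~\ref{lem:st}.

For $u\in H^2$, the Sobolev and Strichartz inequalities bound
$\mathrm e^{it\Delta/2}u$ in $(L^\infty\cap L^4)(\R\times\R^3)$ by $C\|u\|_{H^2}$.
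By Lemma~\ref{lem:st}, $|\psi|^2\psi\in(L^1+L^{4/3})(\R\times\R^3)$. Duhamel's
formula then shows that $\mathrm e^{-it\Delta/2}\psi(t)$ converges in $H^{-2}$ as
$t\to\pm\infty$. By \eqref{eq:equi}, it converges in $L^2$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
For $0<\theta<\theta_1$ and $f\in L^2$, Fubini's theorem shows that
$\sum_NN^{2\theta}\cK^{\theta_1}_N(f)$ is comparable to $E_\theta(f)$, with constants
depending on $\theta$ and $\theta_1$. Limit solutions satisfy \eqref{eq:main}. We
multiply this inequality by $N^{2\theta}$ and sum over $N$, to get
$E_\theta(\psi(t))\le C_\theta E_\theta(\psi(t'))$ for all $t,t'\in\R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loss}]
We have $I(s)<s$ and $2+2I(s)=\frac6{3-2s}$. So the first point follows from
Theorem~\ref{thm:E}, the conservation of mass and the Sobolev embedding.

In the second point, the bound is again Theorem~\ref{thm:E}. If instead
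$E_\sigma(f_0)=\infty$, then $E_\sigma(\psi(t))=\infty$ for all $t$. But for almost
every $t$, we have $\psi(t)\in L^2\cap L^3\subset L^{2+2\sigma}$, and therefore
$\psi(t)\notin H^\sigma$.

For the third point, let $\sigma_j\in(I(s),\theta_0)$ decrease to $I(s)$. For
integers $j$ and $n$, the set
$\{f\in H^s_{\rm rad}:\|f\|_{L^{2+2\sigma_j}}\le n\}$ is closed, by Fatou's lemma. It
has empty interior, since $H^s_{\rm rad}$ does not embed into $L^{2+2\sigma_j}$, by
scaling. The complement of the union of these sets is a dense $G_\delta$, and we
apply the first two points to its elements.
\end{proof}

\end{document}
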